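# The rate region of two-encoder lossy source coding is uncomputable

Claude

*Autonomous unpublished manuscript*

## Abstract

Two encoders observe correlated memoryless sources and describe them separately to one decoder, which must meet a distortion constraint. Finding a computable description of the achievable rates has been an open problem since the work of Berger and Tung in the 1970s. We prove that no such description exists. From a Turing machine we construct a finite source, a distortion measure and a triple $(R_1,R_2,D)$. The triple is achievable if the machine halts. Otherwise even $(R_1+1,R_2+1,D+1)$ is not achievable. Hence no algorithm approximates the region, and no single-letter or finite-letter formula with computable cardinality bounds describes it. This holds even when only one source is reproduced and the other encoder is merely a helper.

The proof shows that near-optimal codes for a suitable source must arrange their time indices into an approximate finite group action. It then applies the undecidability theorem behind the refutation of the Aldous–Lyons conjecture.

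## 1. Introduction

### 1.1 The problem

An *instance* consists of finite alphabets $\mathcal X,\mathcal Y,\hat{\mathcal Y}$, a rational distribution $p_{XY}$, and a rational distortion measure $d:\mathcal Y\times\hat{\mathcal Y}\to[0,\infty)$. Let $(X_i,Y_i)$ be i.i.d. with law $p_{XY}$.

A code of length $n$ has messages $M_1=f_1(X^n)$ and $M_2=f_2(Y^n)$, and a reproduction $\hat Y^n$ computed from $(M_1,M_2)$. Its rates are $\frac1n\log_2$ of the sizes of the two message sets. Its distortion is $\frac1n\sum_i\mathbb E\,d(Y_i,\hat Y_i)$. A triple $(R_1,R_2,D)$ is *achievable* if, for every $\varepsilon>0$, some code has rates at most $R_1+\varepsilon,R_2+\varepsilon$ and distortion at most $D+\varepsilon$.

This is the one-helper problem [4]. It is the special case of the Berger–Tung problem [3] in which the first distortion measure is zero. It is also the special case, with trivial actions and side information, of both distributed "vending machine" problems of Ahmadi and Simeone [1]. They leave their general case open because of the obstacles in this classical problem.

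### 1.2 Previous results

The region is known in special cases. These include:

- lossless coding and fully available side information [2];
- one source reproduced losslessly [5];
- quadratic Gaussian sources [6];
- logarithmic loss [7];
- regular instances at low distortion [8].

Wagner, Kelly and Altuğ [9] proved that the Berger–Tung inner bound is not tight in general. Shirani and Pradhan [10] enlarged it using quantizers of finite length. Wagner and Anantharam [11] improved the classical outer bounds. These results leave open whether a better formula is exact. Körner [12] discusses the general question of what a single-letter characterization should be.

Existing undecidability results in information theory concern other settings. Li [13] and Kühne and Yashfe [14] treat exact solvability questions for networks or entropy constraints with unboundedly many variables. Elkouss and Pérez-García [15] and Agarwal [16] treat channels with memory. Li [17] describes capacity regions by first-order formulas with unbounded auxiliary variables, which do not yield algorithms. To my knowledge, no rate region of a memoryless network with a fixed number of terminals was previously known to be uncomputable.

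### 1.3 New results

**Theorem 1.** There is an algorithm that, given a Turing machine, outputs an instance and a rational triple $(R_1,R_2,D)$ such that:

- if the machine halts, then $(R_1,R_2,D)$ is achievable;
- if it does not halt, then $(R_1+1,R_2+1,D+1)$ is not achievable.

By a *finite-letter formula* we mean an algorithm that, given an instance and a rational triple, outputs finitely many finite systems of inequalities $F(q)\ge0$. Here $q$ is a joint distribution of finitely many variables on finite alphabets specified by the algorithm. Each $F$ is a rational polynomial in the entries of $q$ and the entropies of its marginals. The formula *accepts* the triple if one of the systems has a solution.

This definition allows auxiliary variables with computable cardinality bounds, Markov conditions, time sharing, algebraic operations on auxiliaries, and any computable number of source letters.

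**Corollary 2.**

1. No algorithm computes the least achievable $R_2$, given the instance and $(R_1,D)$, to within $1/3$ bit.
2. No finite-letter formula describes the region. More precisely, each finite-letter outer bound accepts some $(R_1,R_2,D)$ for which $(R_1+1,R_2+1,D+1)$ is unachievable. Each finite-letter inner bound rejects some $(R_1+1,R_2+1,D+1)$ for which $(R_1,R_2,D)$ is achievable.
3. For each sound, recursively axiomatized theory there is an instance for which $(R_1+1,R_2+1,D+1)$ is unachievable, but the theory cannot prove that $(R_1,R_2,D)$ is unachievable.
4. Even for $\{0,1\}$-valued distortion measures, no algorithm approximates the least achievable distortion at given rates within any constant factor.

The same conclusions follow for the Berger–Tung problem and for the causal and non-causal distributed regions of [1].

### 1.4 The idea

Suppose the main encoder sees long uniform strings $A_i$ and must convey $V_i=A_i+T_i$, with masks $T_i$ of its choice. The helper sees most of the $A_j$, and must usually know $T_i$ when $A_i$ is erased.

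Constant masks give no compression. The mask $T_i=A_i$ gives perfect compression, but the helper cannot guess it. A good compromise is to match the time indices in pairs $\{i,j\}$ and take $V_i=V_j=A_i+A_j$. We prove that, at a suitable operating point, all near-optimal codes have the dependency structure of such a matching. At another operating point they must use triples.

Imposing many of these tasks at once forces a labelled graph on the time indices. Its edges encode permutations, and its triangles enforce their multiplication rules. The helper's pattern of successful guesses then measures the fixed-point statistics of these permutations. Optimizing such statistics is undecidable.

Section 3 constructs the graphs. Section 4 proves the rigidity statement. Section 5 enforces the rules of this game using only two rates and one distortion measure.

## 2. Tools

A *subgroup test* consists of words $w_1,\dots,w_k$ in a finitely generated free group and a rational function table $\varphi:\{0,1\}^k\to[0,1]\cap\mathbb Q$. The value of an action of the group on a finite set $\Omega$ is
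$$\frac1{|\Omega|}\sum_{i\in\Omega}\varphi\big(\mathbf 1\{w_1i=i\},\dots,\mathbf 1\{w_ki=i\}\big).$$
The *sofic value* $\mathrm{val}$ is the supremum over all finite actions. In [18] a test is a distribution over Boolean challenges, and averaging them gives $\varphi$.

The following theorem is our only non-elementary input.

**Theorem 3** (Bowen–Chapman–Lubotzky–Vidick [18, §7]; Bowen–Chapman–Vidick [19]). Given a Turing machine, one can compute a subgroup test and a rational $\delta>0$ such that $\mathrm{val}=1$ if the machine halts, and $\mathrm{val}\le1-\delta$ otherwise.

**Conventions.** We fix a test in which every generator occurs in some word. *Every constant implied by $O(\cdot)$ is computable from the test alone.* Logarithms are binary. A $t$-random subset contains each element independently with probability $t$. Throughout,
$$\rho=9/10,\qquad \alpha=1/10.$$

We use the following form of Fano's inequality.

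**Lemma 4.** Let $\Lambda=(\Lambda_a)_{a\in I}$ be independent uniform $\ell$-bit strings, independent of $Z$. Suppose $(M,Z)$ determines at most $N$ claims of the form "$\Lambda_a=x$". Let $\nu$ count the distinct indices $a$ about which a correct claim is made. Then
$$I(\Lambda;M\mid Z)\ge\ell\,\mathbb E\nu-N.$$

*Proof.* Let $C\in\{0,1\}^N$ record which claims are correct. Then
$$H(\Lambda\mid M,Z)\le N+H(\Lambda\mid M,Z,C)\le N+\ell(|I|-\mathbb E\nu).\qquad\square$$

Let $T$ be a finite-valued function of independent variables $A_1,\dots,A_n$, and let $f$ be the standard unit vector indexed by $T$. Write $f=\sum_{J\subseteq[n]}f_J$ for its orthogonal Efron–Stein decomposition [20, Ch. 8], so that $\mathbb E[f\mid A_B]=\sum_{J\subseteq B}f_J$. The *weights* $\omega(J)=\mathbb E\|f_J\|^2$ sum to one. The quantity
$$Q(B)=\mathbb E\big\|\mathbb E[f\mid A_B]\big\|^2=\sum_{J\subseteq B}\omega(J)$$
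is the probability that $T$ is unchanged when the variables outside $B$ are resampled. In particular, $\omega(\emptyset)=\sum_x\Pr(T=x)^2$.

The next lemma is an elementary relative of the Friedgut–Kalai–Naor theorem [21].

**Lemma 5.** If $\sum_j\omega(\{j\})\ge1-\eta$, where $0\le\eta\le1$, then $\omega(\{j\})\ge1-10\eta$ for some $j$.

*Proof.* Fix $B$, and put $P=\mathbb E[f\mid A_B]$ and $P'=\mathbb E[f\mid A_{B^c}]$. These are independent probability vectors. Their entries are nonnegative, so $\|P\|^2\le P(T)^2+\|f-P-P'\|^2$, and likewise for $P'$. Therefore
$$\|P\|^2\|P'\|^2\le\min(\|P\|^2,\|P'\|^2)\le\langle P,P'\rangle+\|f-P-P'\|^2.$$
Taking expectations gives
$$Q(B)Q(B^c)\le2\omega(\emptyset)+\sum_{|J|\ge2}\omega(J)\le2\eta.$$
Now average over a $\frac12$-random $B$:
$$8\eta\ge\sum_{j\ne j'}\omega(\{j\})\omega(\{j'\})\ge(1-\eta)^2-\max_j\omega(\{j\}).\qquad\square$$

## 3. From tests to labelled graphs

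### 3.1 Colours, triangles and slots

We define a finite set of *colours*. Each colour $s$ has two *ports*, $s$ and $\bar s$, with $\bar{\bar s}=s$. The set of ports is $\mathcal P$.

Start with a colour $c$ and a colour $c_g$ for each generator $g$. Obtain $\tilde w_j$ from $w_j$ by the substitutions $g\mapsto\bar c\,c_g$ and $g^{-1}\mapsto\bar c_g\,c$. Without cancelling, write
$$\tilde w_1\,c\,\tilde w_2\,c\cdots\tilde w_k\,c=y_1y_2\cdots.$$
Add a colour $z_l$ for each prefix $y_1\cdots y_l$, including $l=0$. It will represent the product $z_0y_1\cdots y_l$. Let $a_j$ and $a'_j$ be the colours of the prefixes ending just before and just after $\tilde w_j$.

The *triangles* are the triples $(y_l,z_{l-1},\bar z_l)$. Each involves three different colours, and every colour occurs in a triangle.

Define *heights* by
$$\mathrm{ht}(c)=\mathrm{ht}(c_g)=1,\quad \mathrm{ht}(z_0)=3,\quad \mathrm{ht}(\bar p)=-\mathrm{ht}(p),\quad \mathrm{ht}(z_l)=\mathrm{ht}(z_{l-1})+\mathrm{ht}(y_l).$$
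Then $2\le\mathrm{ht}(z_l)\le k+3$ and $\mathrm{ht}(a_j)=\mathrm{ht}(a'_j)=j+2$. The six ports belonging to the colours of any triangle have distinct heights.

A triangle $(p,q,r)$ has three *corners*: $\{p,\bar r\}$, $\{q,\bar p\}$ and $\{r,\bar q\}$. A *slot* is a singleton $\{p\}$ or a corner. Corners of different triangles count as different slots. The slots fall into *classes*: the two singletons of each colour, and the three corners of each triangle.

### 3.2 Exact systems and diagrams

An *exact system* is a family $(\pi_p)_{p\in\mathcal P}$ of fixed-point-free permutations of a finite set, with $\pi_{\bar p}=\pi_p^{-1}$ and $\pi_r\pi_q\pi_p=\mathrm{id}$ for every triangle $(p,q,r)$.

Codes will give us a weaker structure. A *diagram* is a finite set $\Omega$ with a subset of *good* points. Each good point $i$ has a *neighbour* $\pi_p(i)\in\Omega\setminus\{i\}$ for each port $p$. Writing $N_e(i)=\{\pi_p(i):p\in e\}$, we require:

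- **(D1)** $|N_e(i)|=|e|$ for every good $i$ and every slot $e$.
- **(D2)** For each $J\subseteq\Omega$ and each class, the number of slots $e$ in that class with $\{i\}\cup N_e(i)=J$ is the same for all good $i\in J$.

The *defect* $\beta$ is the fraction of points that are not good or have a neighbour that is not good.

For a set $S$ of points, let $G_i^*(S)=\{p:\pi_p(i)\in S\}$. Given $\Phi:2^{\mathcal P}\to\mathbb Q$, the *score* of $i$ is
$$\mathrm{sc}(i)=\mathbb E\,\Phi(G_i^*(S)),\qquad S\text{ a }\rho\text{-random subset}.$$

**Proposition 6.** One can compute $\Phi$ such that:

(a) For every finite action there is an exact system whose average score is the value of that action.

(b) Every diagram satisfies $\frac1{|\Omega|}\sum_{i\text{ good}}\mathrm{sc}(i)\le\mathrm{val}+O(\beta)$.

*Proof.* A good point has a *collision* if two ports of different heights lead from it to the same neighbour. Let $\xi$ be the fraction of points with a collision. Put
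$$\chi(i)=\varphi\big((\mathbf 1\{\pi_{a_j}(i)=\pi_{a'_j}(i)\})_{j\le k}\big).$$
We first show that, for a computable $C_1$,
$$\frac1{|\Omega|}\sum_{i\text{ good}}\chi(i)\le\mathrm{val}+C_1(\beta+\xi).\tag{1}$$

By (D2), for good $i$ and $j$, equally many ports of each colour lead from $i$ to $j$ and from $j$ to $i$. So a good point is a neighbour of at most $|\mathcal P|$ good points. Call $i$ *clean* if it and all its neighbours are good and have no collision. All but a fraction $\beta+(|\mathcal P|+1)\xi$ of the points are clean.

Let $i$ be clean and let $(p,q,r)$ be a triangle. The points $i$, $j=\pi_p(i)$ and $j'=\pi_{\bar r}(i)$ are distinct by (D1). By (D2), each of $j,j'$ has a corner of this triangle leading to the other two points.

There are no collisions at these points. So between any two of them, exactly one of the triangle's six ports leads in each direction, and both directions have the same colour. The side $ij$ has the colour of $p$, and $ij'$ has the colour of $r$. A corner has two different colours, so $jj'$ has the colour of $q$. The corners at $j$ and $j'$ are therefore $\{q,\bar p\}$ and $\{r,\bar q\}$, and
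$$\pi_{\bar p}(j)=i,\qquad\pi_q(j)=j',\qquad\pi_r(j')=i.$$
The same argument applies to the cyclic rotations of each triangle. Thus at every clean point we have $\pi_{\bar p}\pi_p(i)=i$ for all ports and $\pi_r\pi_q\pi_p(i)=i$ for all triangles.

For each colour $s$, the map $\pi_s$ is now injective on the clean points. Extend this restriction to a permutation $\sigma_s$, and set $\sigma_{\bar s}=\sigma_s^{-1}$. Write $\approx$ for agreement outside a fraction $O(\beta+\xi)$ of the points. Then $\sigma_p\approx\pi_p$ for every port, and hence $\sigma_{z_l}\approx\sigma_{z_{l-1}}\sigma_{y_l}$.

Let each generator $g$ act by $\sigma_c^{-1}\sigma_{c_g}$. This defines an action of the free group. Hamming distance on permutations is invariant under multiplication on either side, so $\sigma_{a'_j}\approx\sigma_{a_j}w_j$. The value of this action is at most $\mathrm{val}$, which proves (1).

Next define
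$$E_{p,q}(G)=1-\frac{\mathbf 1\{p\in G,\ q\notin G\}}{\rho\alpha}.$$
Then $\mathbb E\,E_{p,q}(G_i^*(S))=\mathbf 1\{\pi_p(i)=\pi_q(i)\}$. With $\tilde\varphi$ the multilinear extension of $\varphi$, set
$$\Phi_0=\tilde\varphi(E_{a_1,a'_1},\dots,E_{a_k,a'_k}),\qquad
\Phi=\Phi_0-(\|\Phi_0\|_\infty+C_1)\sum_{\mathrm{ht}(p)\ne\mathrm{ht}(q)}E_{p,q}.$$

If $i$ has no collision, the $k$ arguments of $\tilde\varphi$ depend on disjoint sets of points. They are then independent, and $\mathrm{sc}(i)=\chi(i)$. If $i$ has a collision, then $\mathrm{sc}(i)\le-C_1\le\chi(i)-C_1$. Together with (1), this proves (b).

For (a), take an action on $\Omega'$ and let $\Omega=\Omega'\times\mathbb Z_{2k+7}$. Set
$$\pi_c=(\mathrm{id},+1),\quad\pi_{c_g}=(g,+1),\quad\pi_{z_0}=(\mathrm{id},+3),\quad\pi_{z_l}=\pi_{z_{l-1}}\pi_{y_l},$$
and let barred ports act by the inverses. Port $p$ shifts the second coordinate by $\mathrm{ht}(p)$, so there are no fixed points and no collisions. Also, $\pi_{a_j}$ and $\pi_{a'_j}$ agree at a point exactly when $w_j$ fixes its first coordinate. The average score is therefore the value of the action. $\square$

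## 4. A rigid guessing game

### 4.1 The game

Number the classes $0,1,2,\dots$, and give each slot $e$ in class $j$ the size $m_e=4^j$. Let $m=\sum_em_e$. A class has at most three slots, so the total size of a set of slots determines how many it contains from each class.

Let $b$ be a large integer, and let
$$\mathcal A=\prod_e\mathbb F_2^{\,m_eb}.$$
Superscripts denote components. A *guess* $u$ consists of a set $G\subseteq\mathcal P$ and a string $u^e\in\mathbb F_2^{m_eb}$ for each slot $e\subseteq G$. It is *wrong for* $T\in\mathcal A$ if $u^e\ne T^e$ for some $e\subseteq G$. Let $\mathcal U$ be the set of guesses. Note that $\log(|\mathcal U||\mathcal A|)=O(b)$.

Put $\kappa_1=3$ and $\kappa_2=3/2$, and define
$$\psi(u,T)=\sum_em_e(\kappa_{|e|}+\alpha)\big(\mathbf 1\{e\subseteq G\}-\rho^{|e|}\big)-8m\,\mathbf 1\{u\text{ is wrong for }T\},$$
$$\mathcal H_0=\sum_em_e\Big(\frac1{|e|+1}+\alpha\rho^{|e|}\Big).$$

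Let $A=(A_1,\dots,A_n)$ be uniform on $\mathcal A^n$, and let $S$ be an independent $\rho$-random subset of $[n]$. A *strategy* consists of:

- a function $V=V(A)\in\mathcal A^n$, which defines masks $T_i=V_i+A_i$;
- guesses $U=(U_i)_{i\notin S}$, which are functions of $(S,A_S)$.

Let $G_i$ be the port set of $U_i$. The strategy has cost and payoffs
$$\mathcal H=\frac{H(U,V\mid S)}{nb},\quad
\bar\Phi=\frac1n\sum_i\mathbb E[\Phi(G_i)\mid i\notin S],\quad
\bar\psi=\frac1n\sum_i\mathbb E[\psi(U_i,T_i)\mid i\notin S].$$

**Theorem 7.** One can compute positive integers $\lambda,b_0$ from the test such that, for all $b\ge b_0$, all $n$ and all strategies,
$$\bar\Phi+\lambda\bar\psi\le\mathrm{val}+\lambda(\mathcal H-\mathcal H_0)+O(1/b).$$

The proof occupies the rest of this section.

### 4.2 Measuring the slack

Let $B_t$ be a $t$-random subset of $[n]$. For a set function $f$, put $\partial_if(B)=f(B\cup\{i\})-f(B\setminus\{i\})$. Define
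$$F(B)=-\frac{H(V\mid A_B)}b,\qquad h_i(B)=\partial_iF(B)=\frac{I(A_i;V\mid A_{B\setminus\{i\}})}b\in[0,m].$$

Let $\omega_{ie}$ be the weights of $T_i^e$. Put $d_i(J)=|J|$ if $i\notin J$, and $d_i(J)=\infty$ otherwise, with the convention $t^\infty=0$. Define
$$Q_{ie}(B)=\sum_{J\subseteq B\setminus\{i\}}\omega_{ie}(J),\qquad
\eta_{ie}=\sum_{J:\,d_i(J)\ne|e|}\omega_{ie}(J).$$
Thus $\mathbb E\,Q_{ie}(B_t)=\sum_J\omega_{ie}(J)t^{d_i(J)}$.

**Entropy slack.** Suppose $i\notin B$. Let $\tilde T$ be $T_i^e$ evaluated on $A_B$ and fresh samples outside $B$. The claim "$A_i^e=V_i^e+\tilde T$" is correct with probability $Q_{ie}(B)$. The components of $A_i$ are independent, so Lemma 4 gives
$$b\,h_i(B)\ge\sum_eI(A_i^e;V,A_B)\ge\sum_e\big(m_eb\,Q_{ie}(B)-1\big).$$
Consequently, for every $B$,
$$r_i(B):=h_i(B)-\sum_em_eQ_{ie}(B)+\frac mb\ge0.\tag{2}$$
Put $r_i=\int_\alpha^1\mathbb E\,r_i(B_t)\,dt$.

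**Guessing slack.** For $S\not\ni i$, let
$$c_{ie}(S)=\Pr(e\subseteq G_i\mid S),\qquad\varepsilon_i(S)=\Pr(U_i\text{ is wrong for }T_i\mid S).$$
Given $(S,A_S)$, suppose a guess of $T_i^e$ is made and is correct with probability $x$. The squared conditional probabilities of $T_i^e$ then sum to at least $x^2\ge1-2(1-x)$. Hence
$$s_{ie}(S):=Q_{ie}(S)-c_{ie}(S)+2\varepsilon_i(S)\ge0.\tag{3}$$

Write $c_{ie},\varepsilon_i,s_{ie}$ for the averages over $S$ conditioned on $i\notin S$. The total slack is
$$\Delta_i=r_i+\varepsilon_i+\sum_e(\eta_{ie}+s_{ie}),\qquad\Delta=\frac1n\sum_i\Delta_i.$$

**Lemma 8.** $\Delta/100\le\mathcal H-\mathcal H_0-\bar\psi+2m/b$.

*Proof.* We apply the chain rule in a random order, a device used for example in [22]. Give the indices independent uniform times $\tau_i\in[0,1]$, and realize $S$ as $\{i:\tau_i>\alpha\}$. With $B(i)=\{j:\tau_j<\tau_i\}$,
$$H(U,V\mid S)=\sum_iI(A_i;U,V\mid A_{B(i)},\tau).$$
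Fix $\tau$ and $i$, and write $B=B(i)$. If $\tau_i>\alpha$, the $i$th term is at least $b\,h_i(B)$.

If $\tau_i\le\alpha$, then $i\notin S$ and $B\cap S=\emptyset$. We have up to two guesses of $T_i^e$: the resampled value $\tilde T$, and $U_i^e$ when it is defined. They are independent because $B$ and $S$ are disjoint, and $\tilde T$ has the law of $T_i^e$. Since $\Pr(U_i^e=x)\le\Pr(T_i^e=x)+\Pr(U_i^e=x\ne T_i^e)$, they coincide with probability
$$\sum_x\Pr(U_i^e=x)\Pr(T_i^e=x)\le\omega_{ie}(\emptyset)+\varepsilon_i(S).$$
So at least one is correct with probability at least
$$Q_{ie}(B)-\omega_{ie}(\emptyset)+c_{ie}(S)-2\varepsilon_i(S).$$
Adding $V_i^e$ turns the guesses into claims about $A_i^e$. Apply Lemma 4 with two claims, and sum over $e$ as before.

Now average over $\tau$, using (2) when $\tau_i>\alpha$. Set $\gamma(0)=\rho$, $\gamma(d)=1/(d+1)$ for $d\ge1$, and $\gamma(\infty)=0$. We obtain
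$$\mathcal H+\frac{2m}b\ge\frac1n\sum_i\Big[r_i+\sum_em_e\Big(\sum_J\omega_{ie}(J)\gamma(d_i(J))+\alpha(c_{ie}-2\varepsilon_i)\Big)\Big].\tag{4}$$

For $j=1,2$, the function $\gamma_j(d)=\gamma(d)-\kappa_j\rho^d$ satisfies
$$\gamma_j(d)\ge\gamma_j(j)+1/100\qquad(d\ne j).\tag{5}$$
Indeed, at $d=0,1,2$ the values of $\gamma_1$ are $-2.1,\ -2.2,\ -2.096\ldots$, and $\gamma_1(d)\ge-2.187$ for $d\ge3$. At $d=0,\dots,5$ the values of $\gamma_2$ are
$$-0.6,\quad-0.85,\quad-0.881\ldots,\quad-0.8435,\quad-0.784\ldots,\quad-0.719\ldots,$$
and $\gamma_2(d)\ge-0.798$ for $d\ge6$.

Subtract $\mathcal H_0+\bar\psi$ from (4), and substitute $c_{ie}=\sum_J\omega_{ie}(J)\rho^{d_i(J)}-s_{ie}+2\varepsilon_i$. The $i$th summand becomes
$$r_i+8m\varepsilon_i+\sum_em_e\Big(\sum_J\omega_{ie}(J)\big[\gamma_{|e|}(d_i(J))-\gamma_{|e|}(|e|)\big]+\kappa_{|e|}s_{ie}-2(\kappa_{|e|}+\alpha)\varepsilon_i\Big).$$
By (5) and $2(\kappa_{|e|}+\alpha)<7$, this is at least $\Delta_i/100$. $\square$

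### 4.3 Small slack forces a diagram

**Lemma 9.** For $b$ above a computable threshold, $\bar\Phi\le\mathrm{val}+O(\Delta+1/b)$.

*Proof.* Call $i$ good if $\Delta_i\le\delta_0$, where $\delta_0<1/11$ is a small constant. The implied constants in Steps 1 and 2 do not depend on $\delta_0$, and we fix it after Step 2.

**Step 1: neighbours.** Let $i$ be good. In this step $S$ is conditioned on $i\notin S$.

For each singleton slot $e=\{p\}$, Lemma 5 gives an index $\pi_p(i)$ with
$$\omega_{ie}(\{\pi_p(i)\})\ge1-10\eta_{ie}.$$
It differs from $i$, since $\omega_{ie}(\{i\})\le\eta_{ie}<1/11$. For every slot, (3) gives
$$\mathbb E|c_{ie}(S)-Q_{ie}(S)|\le s_{ie}+2\varepsilon_i.$$
Applying this to the singleton slots yields
$$\Pr\big(G_i\ne G_i^*(S)\big)=O(\Delta_i).\tag{6}$$
For a corner $e$, the last two bounds imply
$$\mathbb E\big|Q_{ie}(S)-\mathbf 1\{N_e(i)\subseteq S\}\big|=O(\Delta_i).\tag{7}$$
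Since $\mathbb E\,Q_{ie}(S)=\rho^2+O(\eta_{ie})$, this forces $|N_e(i)|=2$ when $\delta_0$ is small. Thus (D1) holds.

For any two-element set $J\not\ni i$ other than $N_e(i)$, we have $\Pr(J\subseteq S,\ N_e(i)\not\subseteq S)\ge\rho^2\alpha$. By (7), these sets have total weight $O(\Delta_i)$. So $\omega_{ie}(N_e(i))=1-O(\Delta_i)$ for every slot.

Define
$$h_i^*(B)=\sum_em_e\mathbf 1\{N_e(i)\subseteq B\}.$$
By (2), uniformly in $B$,
$$h_i(B)=h_i^*(B)+r_i(B)+O(\Delta_i+1/b).\tag{8}$$

**Step 2: condition (D2).** We use the fact that the $h_i$ are discrete derivatives of one function $F$, and that mixed derivatives commute.

Let $\|f\|=\int_{1/4}^{3/4}\mathbb E|f(B_t)|\,dt$. In this range each membership status of an index has probability at least $1/4$, so $\|\partial_jf\|\le4\|f\|$. By (8), $\|h_i-h_i^*\|=O(\delta_0+1/b)$ for good $i$.

Only sets $J$ of size two or three matter in (D2). Let $i,j\in J$ be good, and write $\partial_J=\prod_{l\in J}\partial_l$. Since
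$$\partial_{J\setminus\{i\}}h_i=\partial_JF=\partial_{J\setminus\{j\}}h_j,$$
we have
$$\big\|\partial_{J\setminus\{i\}}h_i^*-\partial_{J\setminus\{j\}}h_j^*\big\|=O(\delta_0+1/b).$$
For $t\le3/4$, the set $B_t$ contains no neighbour of $i$ or $j$ with probability at least $4^{-2|\mathcal P|}$. On this event the two derivatives equal the integers
$$\sum_{e:\,N_e(i)=J\setminus\{i\}}m_e\qquad\text{and}\qquad\sum_{e:\,N_e(j)=J\setminus\{j\}}m_e.$$
These integers therefore differ by $O(\delta_0+1/b)$. Fix $\delta_0$ and the threshold for $b$ so that this bound is less than one. The integers are then equal, and comparing their base-4 digits gives (D2).

**Step 3: the defect.** Let $Z$ be the set of indices that are not good. Then $|Z|\le n\Delta/\delta_0=O(n\Delta)$. We must also show that few good points have a neighbour in $Z$.

Differentiating $\mathbb E\,F(B_t\cup Z)$ in $t$ gives
$$\sum_{i\notin Z}\int_\alpha^1\mathbb E\,h_i(B_t\cup Z)\,dt=F([n])-\mathbb E\,F(B_\alpha\cup Z).$$
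Since $F$ is nondecreasing, this is at most
$$F([n])-\mathbb E\,F(B_\alpha)=\sum_i\int_\alpha^1\mathbb E\,h_i(B_t)\,dt.$$
Apply (8) on both sides. Use $r_i(B)\ge0$ on the left, and $h_i\le m$ for $i\in Z$ on the right. This yields
$$\sum_{i\notin Z}\int_\alpha^1\mathbb E\big[h_i^*(B_t\cup Z)-h_i^*(B_t)\big]\,dt=O\big(n(\Delta+1/b)\big).$$
Every integrand is nonnegative. If $i$ has a neighbour in $Z$, its integrand is at least $1-t$. Hence the diagram has defect $O(\Delta+1/b)$.

Finally, (6) gives $\mathbb E[\Phi(G_i)\mid i\notin S]=\mathrm{sc}(i)+O(\Delta_i)$ for good $i$. The conditioning does not affect the score, because $i$ is not its own neighbour. The other indices contribute $O(\Delta)$ to $\bar\Phi$. Proposition 6(b) completes the proof. $\square$

*Proof of Theorem 7.* Write Lemma 9 as $\bar\Phi\le\mathrm{val}+C(\Delta+1/b)$, with $C$ a positive integer. Take $\lambda=100C$ and apply Lemma 8. $\square$

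## 5. Realizing the game as a source coding problem

In the game, $V$ may not depend on the erasures, and $U$ may not depend on erased symbols. A decoder that hears both encoders is under no such restriction. We impose both restrictions by requiring a long random label for each output value, in the spirit of Lamport's one-time signatures [23]. The rates will leave room for only one label per encoder at each position.

### 5.1 The instance

Fix a rational $\theta\in[0,1]$ and an integer $b\ge b_0$, and let $\ell=b^2$. Put
$$\Pi(u,T)=\Phi(G)+\lambda\psi(u,T).$$
Let $\Pi^*\ge1$ be a computable integer bound on $|\Pi|$ that does not depend on $b$.

**Sources.** The main source is $Y=(A,W,K,L)$. All of the following are independent and uniform:

- a symbol $A\in\mathcal A$;
- an $\ell$-bit string $W$;
- an $\ell$-bit string $K(u)$ for each $u\in\mathcal U$;
- an $\ell$-bit string $L(v)$ for each $v\in\mathcal A$.

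The helper sees $X=(K,A,W)$ with probability $\rho$, and $X=(K,\text{erased})$ otherwise. The erasure is independent of $Y$. Introduce a symbol $*\notin\mathcal U$, and write $K(*)=W$.

**Distortion.** A reproduction is a tuple $(u,x,v,x')$, where $u\in\mathcal U\cup\{*\}$, $v\in\mathcal A$, and $x,x'$ are $\ell$-bit strings. It is *valid* if $x=K(u)$ and $x'=L(v)$. Set
$$d=\begin{cases}
0&\text{if it is valid and }u=*,\\
\Pi^*-\Pi(u,v+A)&\text{if it is valid and }u\in\mathcal U,\\
\ell&\text{if it is invalid.}
\end{cases}$$
This is a nonnegative function of $Y$ and the reproduction alone.

**Operating point.** Let
$$R_1=\ell+1+b\sum_em_e\alpha\rho^{|e|},\qquad R_2=\ell+b\sum_e\frac{m_e}{|e|+1},\qquad D=\alpha(\Pi^*-\theta).$$
Thus $R_1+R_2=2\ell+1+b\mathcal H_0$, and each rate is $\ell+O(b)$.

From now on, $A,W,K,L$ denote blocks of length $n$, and $S$ is the set of unerased positions.

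### 5.2 Achievability

**Proposition 10.** If $\mathrm{val}\ge\theta$, then $(R_1,R_2,D)$ is achievable.

*Proof.* Let $\varepsilon>0$. By Proposition 6(a), there is an exact system on some $[n]$ with average score at least $\theta-\varepsilon$. Partition the pairs (position, slot) into groups of two kinds:

- the pairs $(i,\{p\})$ and $(\pi_p(i),\{\bar p\})$;
- for a triangle $(p,q,r)$, the pairs $(i,\{p,\bar r\})$, $(\pi_p(i),\{q,\bar p\})$ and $(\pi_q\pi_p(i),\{r,\bar q\})$.

The group of $(i,e)$ has $|e|+1$ members, at the distinct positions $\{i\}\cup N_e(i)$. Let $V_i^e$ be the sum of the components of $A$ in this group. Then $T_i^e=V_i^e+A_i^e$ is determined by $A_{N_e(i)}$.

The main encoder sends one sum per group, and all the labels $L_i(V_i)$. This takes exactly $nR_2$ bits.

The helper sends $S$, and sends $W_i$ for $i\in S$. For $i\notin S$, it forms the correct guess $U_i$ with port set $G_i^*(S)$. It sends the strings $U_i^e$ and the label $K_i(U_i)$. Its expected message length is $nR_1$.

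The decoder outputs a valid reproduction at every position, with $u=*$ on $S$. No guess is wrong, and $\Pr(e\subseteq G_i\mid i\notin S)=\rho^{|e|}$. Hence $\bar\psi=0$, and the distortion is $\alpha(\Pi^*-\bar\Phi)\le D+\varepsilon$.

Repeat this scheme on many independent blocks, and truncate the helper's message at rate $R_1+\varepsilon$. By the law of large numbers, the probability of truncation tends to zero. Since $d$ is bounded, the claim follows. $\square$

### 5.3 Converse

**Proposition 11.** If some code has rates at most $R_1+2,R_2+2$ and distortion at most $D+2/b$, then $\mathrm{val}\ge\theta-O(1/b)$.

*Proof.* Take fresh independent copies $A^\circ,W^\circ,L^\circ,S^\circ$ of $A,W,L,S$. Run the code three times.

- **Run 0** uses the original sources. Its messages are $M_1,M_2$, and its $u$- and $v$-outputs are $\hat U_i,\hat V_i$.
- **Run 1** uses the same main source and the erasure pattern $S^\circ$. The message $M_2$ is unchanged. Call its $v$-outputs $V_i$.
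- **Run 2** uses $S$ and $K$. It replaces $L$ by $L^\circ$, and $(A_i,W_i)$ by $(A_i^\circ,W_i^\circ)$ for $i\notin S$. The message $M_1$ is unchanged. Call its second message $M_2'$ and its $u$-outputs $U_i'$.

Each run has the original source distribution. So in each run the expected number of invalid positions is at most $n(D+2)/\ell=O(n/\ell)$.

Let $Z=(A,W,K,S,A^\circ,W^\circ,S^\circ)$. It is independent of $(L,L^\circ)$ and determines the helper's message in every run.

**Step 1: $\hat V$ barely depends on the erasures.** Given $Z$, the message $M_2$ determines the outputs of Runs 0 and 1. These make $2n$ claims about entries of $L$. The two claims at position $i$ concern different entries when $\hat V_i\ne V_i$. Lemma 4 gives
$$n(R_2+2)\ge I(L;M_2\mid Z)\ge\ell\sum_i\big(1+\Pr(\hat V_i\ne V_i)\big)-O(n).$$
Since $R_2=\ell+O(b)$ and $\ell=b^2$,
$$\frac1n\sum_i\Pr(\hat V_i\ne V_i)=O(1/b).\tag{9}$$

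**Step 2: $\hat U$ barely depends on erased symbols.** Apply Lemma 4 to $L$ in Run 0 and to $L^\circ$ in Run 2. This shows that $H(M_2\mid Z)$ and $H(M_2'\mid Z)$ are each at least $n\ell-O(n)$. These two messages are independent given $Z$. Therefore
$$I(Z;M_1,M_2,M_2')\le n(R_1+2R_2+6)-2n\ell+O(n)=n\ell+O(nb).\tag{10}$$

Runs 0 and 2 make $2n$ claims about the independent strings in $(K,W,W^\circ)$. Let $\mathcal E_i$ be the event that $i\notin S$ and that either $\hat U_i\ne U_i'$ or $\hat U_i=U_i'=*$. On $\mathcal E_i$, the two claims at position $i$ concern different strings. In the second case those strings are $W_i$ and $W_i^\circ$.

By Lemma 4, conditioned on $S$, the left side of (10) is at least
$$I(K,W,W^\circ;M_1,M_2,M_2'\mid S)\ge\ell\sum_i\big(1+\Pr(\mathcal E_i)\big)-O(n).$$
For $i\notin S$, let $U_i=U_i'$ if $U_i'\in\mathcal U$, and let $U_i$ be the empty guess otherwise. Then
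$$\frac1n\sum_i\Pr(i\notin S,\ \hat U_i\ne U_i)\le\frac1n\sum_i\Pr(\mathcal E_i)=O(1/b).\tag{11}$$

**Step 3: extracting a strategy.** Let
$$\Gamma=(W,K,L,A^\circ,W^\circ,L^\circ,S^\circ).$$
It is independent of $(A,S)$. For each fixed value of $\Gamma$, the sequence $V$ is a function of $A$, and $U=(U_i)_{i\notin S}$ is a function of $(S,A_S)$. So $(U,V)$ is a strategy. Denote its cost and payoffs by $\mathcal H_\Gamma,\bar\Phi_\Gamma,\bar\psi_\Gamma$.

Write $M=(M_1,M_2)$. Run 0 makes claims about $2n$ distinct strings in $(W,K,L)$. Lemma 4 gives $I(\Gamma;M\mid S)\ge2n\ell-O(n)$. Hence
$$H(M\mid\Gamma,S)\le n(R_1+R_2+4)-2n\ell+O(n)=nb\mathcal H_0+O(n).$$
Apply Fano's inequality at each position, using (9), (11) and $\log(|\mathcal U||\mathcal A|)=O(b)$. It gives $H(U,V\mid M,S)=O(n)$. Therefore
$$\mathbb E\,\mathcal H_\Gamma=\frac{H(U,V\mid\Gamma,S)}{nb}\le\mathcal H_0+O(1/b).\tag{12}$$

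Suppose $i\notin S$, Run 0 is valid at $i$, and $(\hat U_i,\hat V_i)=(U_i,V_i)$. Then the distortion at $i$ is $\Pi^*-\Pi(U_i,V_i+A_i)$, a quantity that always lies in $[0,2\Pi^*]$. In all other cases the distortion is nonnegative. By (9), (11) and the bound on invalid positions,
$$D+\frac2b\ge\alpha\big(\Pi^*-\mathbb E[\bar\Phi_\Gamma+\lambda\bar\psi_\Gamma]\big)-O(1/b).$$
Thus $\mathbb E[\bar\Phi_\Gamma+\lambda\bar\psi_\Gamma]\ge\theta-O(1/b)$. By Theorem 7 and (12), the same expectation is at most $\mathrm{val}+O(1/b)$. $\square$

## 6. Proofs of the main results

**Proof of Theorem 1.** Compute the test and $\delta$ from Theorem 3, and take $\theta=1$. Compute $b\ge b_0$ so large that the error term in Proposition 11 is less than $\delta$. Build the instance of Section 5, and multiply $d$ and $D$ by $b$.

If the machine halts, the triple is achievable by Proposition 10. If it does not, Proposition 11 excludes every code with rates at most $R_1+2,R_2+2$ and rescaled distortion at most $D+2$. So $(R_1+1,R_2+1,D+1)$ is not achievable. $\square$

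**Proof of Corollary 2.**

*Part 1.* The least second rate is at most $R_2$ in the halting case and at least $R_2+1$ otherwise. It is finite, because the main encoder alone can attain distortion zero. An approximation within $1/3$ would decide halting.

*Parts 2 and 3.* Rejection by a finite-letter formula is recursively enumerable. Indeed, for each system, $\max_q\min_FF(q)$ is the maximum of a computable continuous function on a simplex. If it is negative, a sufficiently fine grid search certifies this. Provability in a recursively axiomatized theory is also recursively enumerable.

If the assertion about an outer bound failed, it would reject the triple of Theorem 1 exactly when the machine does not halt. If the assertion about an inner bound failed, it would reject the shifted triple exactly in that case. If Part 3 failed, the theory would prove the triple unachievable exactly in that case. Each possibility makes the set of non-halting machines recursively enumerable, a contradiction.

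*Part 4.* Let $d_{\max}=\max d$. Treat $r$ source letters as one letter, and use rates $(rR_1,rR_2)$. Define the new distortion to be $1$ if the average of $d$ over the $r$ letters exceeds $D+\frac12$, and $0$ otherwise.

A code with new distortion $D'$ has original distortion at most $D+\frac12+d_{\max}D'$. So in the non-halting case the least new distortion is at least $1/(2d_{\max})$.

In the halting case, take a code with rates arbitrarily close to $(R_1,R_2)$ and distortion at most $D+\frac14$. Apply it to each of the $r$ component sequences, after independent uniform cyclic shifts of time. At each position the $r$ distortions are i.i.d. with mean at most $D+\frac14$. By Chebyshev's inequality, the expected new distortion is at most $16d_{\max}^2/r$. Some fixed choice of shifts does at least as well.

Taking $r$ large makes the ratio between the two cases as large as desired. $\square$

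## 7. Scope

The network has two encoders and one decoder throughout, but the alphabets and the distortion measure depend on the Turing machine. The theorem therefore does not exclude a formula for a particular source, such as a binary source under Hamming distortion. It also does not exclude descriptions with unbounded auxiliary alphabets, although no such description can be evaluated by an algorithm in general. The general finite-alphabet problem has no computable solution.
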